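\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage,mathtools,hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\veps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cor}{cor}
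\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\diag}{diag}
\newcommand{\mtwo}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}[subsubsection]{\bf Theorem}
\newtheorem{proposition}[subsubsection]{\bf Proposition}
\newtheorem{lemma}[subsubsection]{\bf Lemma}
\newtheorem{corollary}[subsubsection]{\bf Corollary}
\newtheorem{definition}[subsubsection]{\bf Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{Mazur's Conjecture for Heegner Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Heegner classes of a non-CM Hilbert modular form of any cohomological weight are non-zero, and span the Bloch--Kato Selmer group, for all but finitely many characters of sign $-1$ in an anticyclotomic tower. No condition is imposed on splitting, slope or residual image. It follows that the big Heegner classes of Coleman families are non-torsion.
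\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the theorems}

Let $f$ be a cuspidal Hilbert newform over a totally real field $F$, whose weights are $\ge 2$ and of equal parity, and let $K$ be a CM quadratic extension of $F$. \emph{We assume throughout that $f$ does not have CM by $K$.} Fix any prime $\ell$, and let $V$ be the dual of the $\ell$-adic Galois representation of $f$.

We call $(f,\chi)$ an \emph{admissible pair} if $\chi$ is an algebraic Gr\"ossencharacter of $K$ such that $V(\chi)$ is conjugate self-dual, and the $\infty$-type of $\chi$ is dominated by the weight of $f$ (see \S\ref{sect:pairs}). The $L$-function of $V(\chi)$ then has a sign $\veps(\chi)=\pm1$. When the sign is $-1$, CM points on a Shimura curve give rise to \emph{Heegner classes} in the Selmer group $H^1_\f(K,V(\chi))$; they are the values of a linear map $z_\chi$ on an automorphic representation. For $F=\QQ$ they include the Abel--Jacobi images of the generalised Heegner cycles of \cite{BDP}, which Jetchev, Loeffler and Zerbes \cite{JLZ} have interpolated in Coleman families.

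The basic question is whether these classes are non-zero. For elliptic curves, Mazur \cite{mazur} conjectured that they are, for almost all characters of an anticyclotomic $\ZZ_p$-extension, and this was proved by Cornut and Vatsal. We prove the corresponding statement in every weight, and we allow ramification at several primes at once. For a finite set $S$ of primes of $F$, let $\Gamma_S$ be the largest torsion-free quotient of the Galois group of the union of the ring class fields of $K$ unramified outside $S$.

\begin{maintheorem}
Let $(f,\chi_0)$ be admissible. Suppose that the primes in $S$ have local degree one and distinct residue characteristics. Then for all but finitely many finite-order characters $\nu$ of $\Gamma_S$, the character $\chi=\chi_0\nu$ satisfies:
\begin{enumerate}[(i)]
\item if $\veps(\chi)=+1$, the central $L$-value of $V(\chi)$ is non-zero;
\item if $\veps(\chi)=-1$, then $z_\chi\ne0$.
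\end{enumerate}
\end{maintheorem}

The primes in $S$ may be split, inert or ramified in $K$, they may divide $\ell$, and $f$ may have any slope or any ramification there. Nothing is assumed about $V$ modulo $\ell$.

For $F=\QQ$ the condition on $S$ is empty. The theorem then covers all but finitely many admissible $\chi$ which have a given $\infty$-type and are unramified outside $S$, so it is an anticyclotomic counterpart of Rohrlich's theorem \cite{rohrlich}. For instance, if $E/\QQ$ is an elliptic curve without CM by $K$, it shows, together with the Gross--Zagier formula of \cite{YZZ}, that $\operatorname{ord}_{s=1}L(E/K,\chi,s)\le1$ for all but finitely many ring class characters unramified outside $S$.

\begin{maintheorem}
Let $(f,\chi)$ be admissible of sign $-1$, and suppose that $\chi^2$ differs from its conjugate under $\Gal(K/F)$. If $z_\chi\neq0$, then $H^1_\f(K,V(\chi))$ is one-dimensional. In particular, it is one-dimensional for all but finitely many $\chi$ in Theorem A(ii).
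\end{maintheorem}

Thus if $S=\{P\}$ and the sign is generically $-1$, the Selmer group of $V(\chi_0)$ over the layer of degree $p^n$ has dimension $p^n+O(1)$, and Heegner classes span a subspace of bounded codimension.

Our last result concerns the setting of \cite{JLZ}, where $F=\QQ$ and $\ell=p$. There a Coleman family $\cF$ determines a two-dimensional rigid space $\tilde V$, a Selmer sheaf over $\tilde V$, and a section $z_\cF$ of this sheaf.

\begin{maintheorem}
Suppose that some classical specialisation of $\cF$ does not have CM by $K$. Then on every irreducible component of $\tilde V$, the class $z_\cF$ is non-torsion and the Selmer sheaf has generic rank one.
\end{maintheorem}

Here is the idea behind Theorem A(ii). Modulo $\ell^m$, the Heegner classes of large conductor are the fibres, at CM points, of a single finite \'etale torsor on a Shimura curve. Suppose these fibres satisfy a fixed linear relation. Equidistribution then forces Frobenius to be constant on the supersingular points modulo $q$, for every $q$ in a Chebotarev set. One would like to contradict Ihara's lemma, but that is not available in this generality. Instead we use all these primes $q$ together: class field theory for the centralisers of elements of the arithmetic group shows that the torsor is Eisenstein.

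\subsection{Relation to earlier work}

In parallel weight 2, with $S$ a single prime, Theorem A is due to Vatsal \cite{vatsal02,vatsal03}, Cornut \cite{cornut} and Cornut--Vatsal \cite{CV05,CV07}, under mild conditions on the level. Aflalo and Nekov\'a\v{r} \cite{AN} extended these methods to ring class towers ramified at several primes. In higher weight, part (i) was studied for one prime by Chida--Hsieh \cite{chidahsieh} and Hung \cite{hung}, under conditions on the level and the residual representation.

The earlier results on part (ii) in higher weight that we know of are for $F=\QQ$. Castella--Hsieh \cite{castellahsieh} and Burungale \cite{burungale1,burungale2} use the formula of \cite{BDP} or its analogues, which require $\ell$ to split in $K$. Howard \cite{howard} treats primes $\ell$ different from the prime of the tower; the idea of reducing to weight 2 by working with torsion coefficients is his. For $\ell=p$ inert in $K$, non-triviality still appears as a hypothesis in the main conjecture for ordinary forms proved by Longo--Pati--Vigni \cite[Theorem B]{LPV}.

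Theorem B follows Kolyvagin's method \cite{kolyvagin}, as developed in \cite{BD,nekovar92,nekovar07}. Many cases are known under additional hypotheses (see \cite{castellahsieh,fouquet,KO}), and we give a proof that needs none of them. Our definition of Heegner classes is close to that of Disegni \cite{disegni}.

Three ideas in the proof of Theorem A are borrowed. Lemma \ref{lem:null} is an instance of the linearisation technique of Dani--Margulis \cite{DM}. Lemma \ref{lem:glue} is an abelian form of an argument of Ihara \cite{ihara}. Lemma \ref{lem:eis} is modelled on Prasad and Rapinchuk's treatment of congruence kernels for Chebotarev sets of primes \cite{PR}.

\subsection{Potential generalisations}

Theorem C is the rank statement of the main conjecture asked for in \cite{JLZ}; we do not prove the equality of characteristic ideals. We also say nothing about the lines in $\tilde V$ on which only $f$ varies. In weight $>2$ we do not show that the central derivative is non-zero, since non-degeneracy of the height pairing is unknown.

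The finite exceptional set in Theorem A is ineffective, and in part (ii) it may depend on $\ell$. For primes of higher local degree we obtain only the existence statement of Theorem \ref{thm:exist}.

\section{Notation and conventions}

\subsection{Admissible pairs}
\label{sect:pairs}

A hat denotes finite ad\`eles. We write $\eta$ for the quadratic character of $K/F$, and $\tau\in G_F$ for a complex conjugation. We fix an isomorphism $\overline\QQ_\ell\cong\CC$ and a large finite extension $L/\QQ_\ell$, with integers $\cO$. The Artin map $t\mapsto\sigma_t$ sends uniformisers to arithmetic Frobenius elements. Gr\"ossencharacters are regarded as $\ell$-adic Galois characters, and hence as characters of $\hK^\times/K^\times$.

Put $\omega=\det V\cdot\chi_{\mathrm{cyc}}^{-1}$, and $a_q=\tr(\Fr_q\mid V)$ for unramified primes $q$.

\begin{definition}
The pair $(f,\chi)$ is \emph{admissible} if $\chi|_{\hF^\times}=\omega^{-1}$, and at each real place the weight $k$ of $f$ and the $\infty$-type $(a,b)$ of $\chi$ satisfy $|a-b|\le k-2$.
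\end{definition}

For such a pair $V(\chi)^\tau\cong V(\chi)^*(1)$. Fix a stable lattice $T\subset V$. As $f$ has no CM by $K$, the restriction $V|_{G_K}$ is absolutely irreducible, so $V$ has no invariants over $K^\ab$. We fix an integer $d\ge1$ killing the finite group $H^0(K^\ab,V/T)$. It also kills each $H^0(K^\ab,T/\ell^m)$, and the torsion in $H^1(K^\ab,T)$.

\subsection{Anticyclotomic towers}

Let $S$ be any finite non-empty set of primes of $F$. Put $C_v=K_v^\times$ if $v$ ramifies in $K$, and $C_v=\cO_{K,v}^\times$ otherwise, and define
\[ C^S=\hF^\times\prod_{v\notin S}C_v,\qquad \cG_S=\hK^\times/K^\times C^S. \]
The map $\prod_{P\in S}\cO_{K,P}^\times/\cO_{F,P}^\times\to\cG_S$ has finite kernel and cokernel. So the torsion subgroup $\Delta$ of $\cG_S$ is finite, and $\Gamma_S=\cG_S/\Delta$. If $S$ is as in Theorem A, then $\Gamma_S=\prod_{P\in S}\Gamma_{\{P\}}$, with $\Gamma_{\{P\}}\cong\ZZ_p$.

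Let $U_{P,n}=1+P^n\cO_{K,P}$. A character of $\Gamma_S$ has \emph{conductor} $n=(n_P)_{P\in S}$ if, for each $P$, it is trivial on $U_{P,n_P}$ but not on $U_{P,n_P-1}$. We write $n\to\infty$ to mean that every $n_P$ tends to infinity.

\begin{definition}
Elements $\delta_1,\dots,\delta_h\in\hK^\times$ are \emph{$S$-independent} if $(\delta_i\delta_j^{-1})_S\notin K^\times F_S^\times$ for $i\ne j$.
\end{definition}

\begin{lemma}
\label{lem:indep}
Any set of representatives for $\Delta$ is $S$-independent.
\end{lemma}

\begin{proof}
Let $\delta$ be torsion in $\cG_S$, with $\delta_S\in K^\times F_S^\times$. We may assume that $\delta_S=1$. Write $\delta^e=xc$ with $e\ge1$, $x\in K^\times$ and $c\in C^S$. The components at $S$ show that $x\in F^\times$, so $\delta^e\in C^S$. Each $K_v^\times/F_v^\times C_v$ is torsion-free, so $\delta\in C^S$.
\end{proof}

\subsection{Local embeddings}

For $P\in S$, choose a uniformiser $\varpi$ and write $\cO_{K,P}=\cO_{F,P}[\theta]$. We embed $K_P$ in $M_2(F_P)$ by $\theta\mapsto\mtwo{0}{1}{-\theta\bar\theta}{\theta+\bar\theta}$. Put $u(y)=\mtwo1y01$ and $g_n=\prod_{P\in S}\diag(\varpi^{n_P},1)$. Then
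\begin{equation}
\label{eq:limit}
g_n^{-1}(1+\varpi^{n_P}y\theta)g_n\longrightarrow u(y)\qquad(n\to\infty)
\end{equation}
in $\GL_2(F_P)$, uniformly for $y$ in compact sets. Whenever a quaternion algebra containing $K$ is split at $S$, we choose the splitting to induce these embeddings.

\section{Heegner classes}

\subsection{Quaternion algebras}

Let $(f,\chi)$ be admissible. By the theorem of Tunnell and Saito (see \cite[Chapter 1]{YZZ}), at each place $v$ there is exactly one local quaternion algebra on which the transfer of $f$ has a non-zero $(K_v^\times,\chi_v^{-1})$-equivariant functional. Let $\Sigma$ be the set of places where this algebra is ramified. Then $\Sigma$ contains the real places, and $\veps(\chi)=(-1)^{\#\Sigma}$. It contains no place which splits in $K$, and no place where $\chi$ is sufficiently ramified.

If $\#\Sigma$ is even (the \emph{definite case}), let $B/F$ be the quaternion algebra ramified at $\Sigma$. If $\#\Sigma$ is odd (the \emph{indefinite case}), let $B$ be ramified at $\Sigma$ minus one real place. Fix an embedding $K\subset B$. A superscript $1$ denotes elements of reduced norm one.

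Let $W$ be the algebraic representation of $B^\times$ over $L$ given by the weight of $f$, and let $\pi$ be the finite part of the transfer of $f$ to $B^\times$. We let $\hB^\times$ act on
\[ \Pi=\pi\otimes W^*, \]
acting on the second factor through $B_\ell^\times$. This representation is irreducible. We normalise it so that its central character is $\omega$, and $T_q$ acts on spherical vectors by $a_q$. By admissibility, the algebraic part of $\chi^{-1}$ occurs in $W^*|_{K^\times}$; let $e_\chi$ be an eigenvector for it.

For a prime $w\nmid\ell$ where $\pi$ is unramified, let $\Theta_w$ be the Hecke operator of $\SL_2(F_w)$ attached to $\diag(\varpi_w,\varpi_w^{-1})$, minus its degree. It kills $\SL_2(F_w)$-invariant vectors in any representation. On spherical vectors in $\Pi$ it acts by
\begin{equation}
\label{eq:theta}
a_w^2\,\omega(\varpi_w)^{-1}-(\N w+1)^2,
\end{equation}
which is non-zero because $\pi_w$ is generic.

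\subsection{The definite case}

Here $\Pi$ is a space of continuous functions $B^\times\backslash\hB^\times\to L$. Let $z(\phi)$ be the restriction of $\phi$ to $\hK^\times$. It is a finite sum of eigenfunctions for translation, and we let $z_\chi(\phi)$ be its $\chi^{-1}$-component. This is a toric period, so by Waldspurger's theorem \cite{waldspurger}, if $z_\chi\neq0$ then the central $L$-value of $V(\chi)$ is non-zero.

\subsection{The indefinite case}

Let $X=\varprojlim X_U$ be the tower of Shimura curves over $F$ attached to $B$, and let $\bar X=X_{\bar F}$. All levels $U=\prod U_v$ are taken sufficiently small. The fixed point of $K^\times$ gives CM points $[g]\in X(K^\ab)$, for $g\in\hB^\times$. We choose the sign of the Shimura datum so that
\[ \sigma_t[g]=[tg]\qquad(t\in\hK^\times). \]
Let $\cW$ be the sheaf attached to $W$. By \cite{carayol2} there is an equivariant embedding
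\begin{equation}
\label{eq:carayol}
\pi\hookrightarrow\varinjlim H^1(\bar X_U,\cW\otimes V)^{G_F}.
\end{equation}
By \cite{carayol2,saito}, the Weil--Deligne representations of $V(\chi)$ are pure of weight $-1$. Hence, over any finite extension of $K_v$, we have $H^1=0$ if $v\nmid\ell$, and $H^1_{\mathrm e}=H^1_\f=H^1_{\mathrm g}$ if $v\mid\ell$.

For a finite Galois module $M$, put $H^1(X,M)=\varinjlim H^1(X_U,M)$. For a class $c$ we write $c(x)$ for its pullback to a point $x$, and $\bar c$ for its restriction to $\bar X$. Thus $(gc)(x)=c(xg)$. Put $\widehat H^1(X,V)=\big(\varprojlim_m H^1(X,T/\ell^m)\big)[1/\ell]$, and similarly for $\bar X$.

\begin{proposition}
\label{prop:j}
The map \eqref{eq:carayol} lifts to an equivariant map $\pi\to\varinjlim H^1(X_U,\cW\otimes V)$. The induced map $j:\Pi\to\widehat H^1(X,V)$ remains injective after restriction to $\bar X$.
\end{proposition}

\begin{proof}
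The group $\hB^1$ acts trivially on the set of components of $\bar X$. So for almost all $w$, the operator $\Theta_w$ kills the terms $H^i(F,H^0(\bar X_U,\cW)\otimes V)$ of the Hochschild--Serre spectral sequence. Each class in $\pi^U$ therefore has a unique lift on which $\Theta_w$ acts by \eqref{eq:theta}. The $\Theta_w$ commute, so this lift is independent of $w$, and hence equivariant.

Trivialising $\cW$ on $X$ gives $j$. The kernel of $H^1(\bar X_U,\cW)\to\widehat H^1(\bar X,L)\otimes W$ comes from the cohomology of $U$ with coefficients in the completed $H^0$, so it too is killed by $\Theta_w$. Thus $j$ is non-zero after restriction to $\bar X$, and $\Pi$ is irreducible.
\end{proof}

\begin{definition}
For $\phi\in\Pi$, put $z(\phi)=j(\phi)([1])\in H^1(K^\ab,V)$.
\end{definition}

We have $z(g\phi)=j(\phi)([g])$ and $z(t\phi)=\sigma_tz(\phi)$. Since $\phi$ is locally algebraic, $z(\phi)$ is a finite sum of eigenvectors for $\Gal(K^\ab/K)$, after extending scalars. By inflation-restriction its $\chi^{-1}$-component is a class
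\[ z_\chi(\phi)\in H^1(K,V(\chi)). \]
This is the Heegner class. By Poincar\'e duality it is, up to a non-zero factor, the pairing of $\phi$ with the \'etale Abel--Jacobi image of the $\chi$-weighted CM cycle. For modular curves this is the description in \cite[\S\S3.4--3.5]{JLZ}.

\subsection{Classes at finite level}
\label{sect:finite}

Let $\phi=\phi^\infty\otimes e_\chi$ with $\phi^\infty\in\pi^U$. After scaling, $\phi^\infty$ is represented by an exact Hecke eigenclass $c\in H^1(X_U,\cW^\circ\otimes T)$, where $\cW^\circ$ is a lattice on which $e_\chi$ is integral. Shrink $U$ so that $\chi$ is algebraic on $U\cap\hK^\times$, and $U\cap K^\times\subset F^\times$.

For $g$ with $g_\ell=1$, let $H_g/K$ be the field of definition of $[g]$ on $X_U$. Pulling back $c$ and applying $e_\chi$ gives a class
\[ y_g\in H^1(H_g,T(\chi)). \]
The corestriction of $y_1$ to $K$ is a non-zero multiple of $z_\chi(\phi)$.

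\begin{proposition}
The classes $y_g$, and hence the classes $z_\chi(\phi)$, lie in $H^1_\f$.
\end{proposition}

\begin{proof}
By purity it suffices to show that the associated extensions are de Rham. They are subquotients of $H^1_c(\bar X_U\smallsetminus Z,\cW)\otimes V$, where $Z$ consists of $[g]$ and the support of $\Theta_w[g]$. (For open modular curves we use here that $\pi$ is cuspidal.) The sheaf $\cW$ is de Rham \cite[Theorem 1.2]{liuzhu}, so this cohomology is de Rham, by \cite[Theorem 1.1]{DLLZ} and duality.
\end{proof}

\section{Distribution of toric orbits}

\subsection{Statement}

In this section $D\supset K$ is a totally definite quaternion algebra over $F$, split at $S$. For $\#S=1$ the following result is contained in \cite{CV05}.

\begin{proposition}
\label{prop:equi}
Let $\delta_1,\dots,\delta_h$ be $S$-independent. Let $\varphi_1,\dots,\varphi_h$ be functions from $D^\times\backslash\hD^\times$ to an abelian group, right-invariant under an open subgroup. Suppose that
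\[ \sum_i\varphi_i(\delta_itg_n)=0\qquad\text{for all }t\in\hK^\times, \]
for a sequence $n\to\infty$ along which $\eta(\nr g_n)$ has a constant value $\mathsf s$. Then $\varphi_1$ is constant on $y\hD^1$ whenever $\eta(\nr y)=\mathsf s$.
\end{proposition}

Fix $P\in S$. We use the following consequence of the theorems of Ratner \cite{ratner} and Margulis--Tomanov \cite{MT}.

\begin{theorem}[{see \cite[\S2]{CV05}}]
\label{thm:ratner}
Let $\Lambda_1,\dots,\Lambda_h$ be cocompact lattices in $\SL_2(F_P)$. Suppose that for $i\ne j$ no $u(F_P)$-conjugate of $\Lambda_i$ is commensurable with $\Lambda_j$. Then the diagonal image of $u(F_P)$ is dense in $\prod_i\Lambda_i\backslash\SL_2(F_P)$.
\end{theorem}

Let $Y$ be the compact space $D^\times\backslash\hD^\times/\overline{\cO_F^\times}$. Let $\mu_n$ be the image in $Y^h$ of the Haar probability measure of $\hK^\times/\overline{K^\times}$ under $t\mapsto(\delta_itg_n)_i$. Passing to a subsequence, we may assume that $\mu_n$ converges weakly to a measure $\mu$. By \eqref{eq:limit}, $\mu$ is invariant under the diagonal action of $u(F_P)$.

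Put $G=\hD^\times/\hF^\times$, which contains $D^\times/F^\times$ as a discrete subgroup. Call $(y_i)\in Y^h$ \emph{singular} if, for some $i\ne j$ and $\gamma\in D^\times/F^\times$, the $P$-component of $y_i^{-1}\gamma y_j\in G$ lies in $u(F_P)$.

\subsection{The singular set}

\begin{lemma}
\label{lem:null}
The singular set has $\mu$-measure zero.
\end{lemma}

\begin{proof}
For $m\in\PGL_2(F_v)$ put
\[ \|m\|=\frac{\max|m_{ab}|}{|\det m|^{1/2}},\qquad \rho(m)=\frac{\max(|m_{21}|,|m_{11}-m_{22}|)}{|\det m|^{1/2}}, \]
so that $\rho$ vanishes exactly on $u(F_v)$. Fix $i\neq j$, and a compact open subset $\Omega^S$ of the part of $G$ away from $S$. Let
\[ \Omega(R,\xi)=\{m\in G: m^S\in\Omega^S,\ \|m_v\|\le R\text{ for }v\in S,\ \rho(m_P)\le\xi\}. \]
Let $O(R,\xi)\subset Y^h$ be the set where $y_i^{-1}\gamma y_j\in\Omega(R,\xi)$ for some $\gamma$. It is open for $\xi>0$. The singular set is a countable union of sets $O(R,0)$, so it suffices to show that these are null.

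\emph{Step 1. For each $R$ there is $\xi>0$ such that, for any $y_i,y_j\in G$, at most one $\gamma$ satisfies $y_i^{-1}\gamma y_j\in\Omega(R,\xi)$.}

If $\gamma$ and $\gamma'$ both do, then $\gamma^{-1}\gamma'$ is conjugate to an element of $\Omega^{-1}\Omega$, where $\Omega=\Omega(R,\xi)$. Its invariant $\tr^2/\nr\in F$ lies in a compact subset of $\hF$, and lies in $[0,4]$ at each real place. So it belongs to a finite set independent of $\xi$. As $\xi\to0$ it tends $P$-adically to $4$, so for small $\xi$ it equals $4$. Since $D$ is a division algebra, $\gamma^{-1}\gamma'$ is then central.

Now fix $t_0\in\hK^\times$. For $x\in\cX=\prod_{v\in S}\varpi_v\cO_{F,v}$, put $t_x=1+x\theta\in K_S^\times$, and define
\[ m_\gamma=t_0^{-1}\delta_i^{-1}\gamma\delta_jt_0,\qquad m_\gamma(x)=g_n^{-1}t_x^{-1}m_\gamma t_xg_n. \]

\emph{Step 2. Given $R$, the following holds for large $n$: for every $\gamma$ with $m_\gamma^S\in\Omega^S$, there are $v\in S$ and $x\in\cX$ with $\|m_\gamma(x)_v\|>R$.}

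Suppose this fails for $\gamma$, and let $v\in S$. Represent $m_{\gamma,v}$ by a matrix whose determinant has valuation 0 or 1. Write it as $\alpha+\beta$, with $\alpha\in K_v$ and $\beta t=\bar t\beta$ for $t\in K_v$. Its conjugate by $t_x$ is $\alpha+(\bar t_x/t_x)\beta$, and the points $\bar t_x/t_x$ do not lie on an affine line in $K_v$. Hence the $g_n$-conjugates of $\alpha$, $\beta$ and $\theta\beta$ are bounded, and the upper right entries of these three matrices are $O(\varpi^{n_v})$.

It follows that $\alpha$ is within $O(\varpi^{n_v})$ of a scalar, and that the second column of $\beta$ is $O(\varpi^{n_v})$. The second basis vector generates $F_v^2$ over $K_v$, so $\beta=O(\varpi^{n_v})$. Thus $m_{\gamma,S}\to1$ as $n\to\infty$. In particular $\gamma$ lies in a finite set, and for large $n$ we have $m_{\gamma,S}=1$. Then $\gamma$ commutes with $K$, so $\gamma\in K^\times$ and $(\delta_i\delta_j^{-1})_S\in K^\times F_S^\times$. This contradicts $S$-independence.

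\emph{Step 3.} Given $R$ and $0<\epsilon<1$, put $R'=R/\epsilon$. Choose $\xi$ as in Step 1, and $n$ as in Step 2, for $R'$. Let $E_\gamma(R',\xi)$ be the set of $x\in\cX$ with $m_\gamma(x)\in\Omega(R',\xi)$. These sets are disjoint, by Step 1.

Each non-empty one is a product over $S$. At the place $v$ given by Step 2, its factor is a proper subset of the form $\{Q\le1\}$, where $Q$ is a maximum of absolute values of quadratic polynomials, each multiplied by a positive constant. The corresponding factor of $E_\gamma(R,\epsilon\xi)$ is $\{Q\le\epsilon\}$. Write $\{Q\le1\}$ as a disjoint union of maximal balls. On the next larger ball containing any one of them, one of the polynomial terms exceeds 1. By Lagrange interpolation, $\{Q\le\epsilon\}$ occupies a proportion at most $C\epsilon^{1/2}$ of each maximal ball, with $C$ depending only on $S$. Giving $\cX$ total mass one, we get
\[ \sum_\gamma\operatorname{vol}E_\gamma(R,\epsilon\xi)\le C\epsilon^{1/2}\sum_\gamma\operatorname{vol}E_\gamma(R',\xi)\le C\epsilon^{1/2}. \]
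The measure $\mu_n$ is the average, over $t_0$, of the image of the measure on $\cX$ under $x\mapsto(\delta_it_0t_xg_n)_i$. So Fatou's lemma gives $\limsup\mu_n(O(R,\epsilon\xi))\le C\epsilon^{1/2}$. This set is open, so $\mu(O(R,0))\le C\epsilon^{1/2}$. Now let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:equi}}

The locally constant function $\sum_i\varphi_i(y_i)$ vanishes on the support of $\mu$. Let $(y_i)$ be a non-singular point of the support. Let $U^P$ be an open compact subgroup away from $P$ fixing every $\varphi_i$, and put
\[ \Lambda_i=\{(y_i^{-1}\gamma y_i)_P:\gamma\in D^1,\ (y_i^{-1}\gamma y_i)^P\in U^P\}. \]
This is an arithmetic cocompact lattice, whose commensurator in $\PGL_2(F_P)$ is the image of $y_i^{-1}D^\times y_i$. So non-singularity gives the hypothesis of Theorem \ref{thm:ratner}. Since the support is $u(F_P)$-invariant, we get $\sum_i\varphi_i(y_ib_i)=0$ for all $b_i\in\SL_2(F_P)$.

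Hence $\varphi_1$ is constant on $y_1\SL_2(F_P)$, and by strong approximation it is constant on $y_1\hD^1$. This property depends only on $\nr y_1$, and is locally constant. By Lemma \ref{lem:null}, non-singular points are dense in the support. On the support, $\nr y_1$ ranges over the whole coset $\{\eta=\mathsf s\}$ of $\hF^\times/\overline{F_+^\times}$, which proves the proposition. \qed

\section{Torsors at CM points}

In this section $B$ is indefinite and $M$ is a finite $\cO[G_F]$-module. A class $c\in H^1(X_U,M)$, restricted to the identity component of $\bar X_U$, gives a homomorphism $\Lambda\to M$, where $\Lambda=B^1\cap U$. For a prime $q$, put $\Lambda[1/q]=B^1\cap U^qB_q^\times$.

\subsection{Supersingular points}
\label{sect:ss}

We recall some geometry from \cite{carayol1,jarvis}, and from \cite{DR} for modular curves, which we compactify; see also \cite[\S3]{CV05}. For almost all primes $q$ inert in $K$, with residue field $k$, the following hold.
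\begin{enumerate}[(a)]
\item The curve $X_U$ has good reduction at $q$. On supersingular points, $\Fr^2$ acts as the central element $\varpi_q$.
\item Let $D\supset K$ be the totally definite algebra ramified at $q$ with $\hD^q=\hB^q$. The supersingular set is $D^\times\backslash\hD^\times/U^q\cO_{D_q}^\times$. The component map is $\nr$, Frobenius acts as a uniformiser of $D_q$, and $[g]$ reduces to the class of $g$ for $g\in\hK^\times\hB^{q,\times}$.
\item Suppose $\varpi_q$ acts trivially on $X_U$. Then the special fibre of $X_{U\cap U_0(q)}$ consists of two copies of $X_{U,k}$, each supersingular point $x$ of the first being glued to $\Fr(x)$ in the second. The two degeneracy maps $(\mathrm{pr}_1,\mathrm{pr}_2)$ are $(\mathrm{id},\Fr)$ on the first copy, and $(\Fr,\mathrm{id})$ on the second.
\end{enumerate}

Suppose that $\varpi_q$ acts trivially on $X_U$, that $M$ is unramified at $q$ with $\Fr_q^2=1$, and that $c$ extends to the proper model at $q$. Every supersingular point $x$ is then rational over the quadratic extension $k_2$ of $k$. We let $\varphi_c(x)\in M$ be the value of $c(x)$ on the Frobenius of $k_2$.

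\begin{lemma}
\label{lem:glue}
If $\varphi_c$ is constant on the supersingular points of each geometric component, then $c:\Lambda\to M$ extends to $\Lambda[1/q]$.
\end{lemma}

\begin{proof}
Let $Z$ be the $M$-torsor on $X_{U,\bar k}$ given by $c$. Since it is defined over $k_2$, Frobenius gives an isomorphism $\beta:Z\to(\Fr^2)^*Z$. On the fibre at a supersingular point $x$, this is translation by $\varphi_c(x)$, up to a universal sign. Changing $\beta$ by a constant on each component, we may make it the identity on all these fibres.

On the special fibre in (c), compare $\mathrm{pr}_1^*Z$ with $\mathrm{pr}_2^*\Fr^*Z$. They are isomorphic via $\beta$ on the first copy, and equal on the second. The two identifications agree at the nodes, so the torsors are isomorphic.

By proper base change, $\mathrm{pr}_1^*\bar c$ lies in the image of $\mathrm{pr}_2^*$ in characteristic zero. So $c|_{\Lambda\cap\Lambda'}$ extends to $\Lambda'$, the stabiliser in $\Lambda[1/q]$ of a vertex adjacent to the one fixed by $\Lambda$ in the tree of $\SL_2(F_q)$. By strong approximation, $\Lambda[1/q]=\Lambda*_{\Lambda\cap\Lambda'}\Lambda'$.
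\end{proof}

\subsection{A substitute for Ihara's lemma}

Conjugation by $B^1$ extends to a smooth action of $\hB^1$ on $\varinjlim_U\Hom(B^1\cap U,M)$. This group is the $H^1$ of the identity component of $\bar X$.

\begin{lemma}
\label{lem:eis}
Let $E/F$ be finite Galois, and let $\cQ$ consist of almost all primes with a given Frobenius class in $\Gal(E/F)$. Suppose that $c:\Lambda\to M$ extends to $\Lambda[1/q]$ for every $q\in\cQ$. Then the image of $c$ in the direct limit is fixed by $\SL_2(F_w)$, for every $w$ with $U_w=\GL_2(\cO_{F,w})$.
\end{lemma}

\begin{proof}
Put $U^1=U\cap\hB^1$ and $e=[E:F]!$. Let $\gamma\in\Lambda$ generate a quadratic field $F'=F(\gamma)$ which does not embed in $E$. Let $t\in\widehat{F'}{}^\times$ have norm one, and use strong approximation to write $t=bu$ with $b\in B^1$, $u\in U^1$. Then $b^{-1}\gamma b=u\gamma u^{-1}$ lies in $\Lambda$, and
\[ \Psi(t)=c(b^{-1}\gamma b) \]
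is independent of the choice of $b$.

The function $\Psi$ is invariant under the norm-one elements of $F'$, and under those of $U\cap\widehat{F'}{}^\times$. It is also invariant under the norm-one elements of $F'_q$, for $q\in\cQ$. Indeed, multiplying $t$ by such an element multiplies $b$ on the right by an element of $\Lambda[1/q]$, and $c$ extends to a homomorphism from $\Lambda[1/q]$ to an abelian group.

So $x\mapsto\Psi(x/\bar x)$ factors through the Galois group of a finite abelian extension of $F'$ in which all primes above $\cQ$ split completely. As $F'$ and $E$ are linearly disjoint, these primes have density at least $1/[E:F]$. The extension therefore has degree at most $[E:F]$, and
\begin{equation}
\label{eq:psi}
\Psi(t^e)=c(\gamma)\qquad\text{for all }t=x/\bar x.
\end{equation}

Now let $a=\diag(\varpi_w^e,\varpi_w^{-e})\in\SL_2(F_w)$, and choose $b\in B^1\cap aU^1$. Fix a prime $w'\neq w$ split completely in $E$. Let $\Omega$ be the set of $\gamma\in U^1$ such that:
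\begin{itemize}
\item $\gamma_w=\kappa\lambda\kappa^{-1}$, with $\lambda$ diagonal and non-central, and $\kappa\in U_w^1\cap aU^1_wa^{-1}$;
\item $\gamma_{w'}$ generates a quadratic field over $F_{w'}$.
\end{itemize}
This is a non-empty open subset of $U^1\cap bU^1b^{-1}$. For $\gamma\in B^1\cap\Omega$, the second condition shows that $F(\gamma)$ does not embed in $E$. Apply \eqref{eq:psi} to $t=\kappa\diag(\varpi_w,\varpi_w^{-1})\kappa^{-1}$. Since $t^e=\kappa a\kappa^{-1}\in aU^1=bU^1$, we get $c(b^{-1}\gamma b)=c(\gamma)$.

Thus the homomorphism $\gamma\mapsto c(b^{-1}\gamma b)-c(\gamma)$ vanishes on $B^1\cap\Omega$. By strong approximation this set contains a coset of a congruence subgroup, so the homomorphism vanishes on that subgroup. Hence the class of $c$ is fixed by $b$, and so by $a$. Finally, $a$ and $\SL_2(\cO_{F,w})$ generate $\SL_2(F_w)$.
\end{proof}

\subsection{Linear relations between fibres}

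\begin{proposition}
\label{prop:torsor}
Let $c\in H^1(X_U,M)$, let $w\nmid\ell$ satisfy $U_w=\GL_2(\cO_{F,w})$, and suppose that $d$ kills $H^0(K^\ab,M)$. Let $\delta_1,\dots,\delta_h$ be $S$-independent, and let $\lambda_i\in\cO$. If
\[ \sum_i\lambda_i\,c([\delta_ig_n])=0\quad\text{in }H^1(K^\ab,M) \]
for a sequence $n\to\infty$, then $d\lambda_1\Theta_w\bar c=0$ in $H^1(\bar X,M)$.
\end{proposition}

\begin{proof}
Shrinking $U$ at $\ell$, we may assume that $c$ is unramified at any cusps. It then extends to the proper model at almost all primes.

Put $U_Z=U\cap\hF^\times$, and let $K'\subset K^\ab$ be the fixed field of $U_Z$. All the points $[g]$ of $X_U$ are rational over $K'$. Conjugating the relation by $\sigma_t$ and using inflation-restriction, we get
\begin{equation}
\label{eq:rel}
\sum_id\lambda_i\,c([\delta_itg_n])=0\quad\text{in }H^1(K',M),\qquad\text{for all }t\in\hK^\times.
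\end{equation}

Let $E/F$ be a finite Galois extension which trivialises $M$, and contains $K$ and the totally real class field with group $\hF^\times/F^\times U_Z$. Let $\cQ$ be the set of sufficiently large primes whose Frobenius in $E$ is conjugate to $\tau$. A prime $q\in\cQ$ is inert in $K$, the element $\Fr_q^2$ is trivial on $M$, and $\varpi_q\in F^\times U_Z$. So $\varphi_c$ is defined.

A Frobenius element of $G_{K_q}$ lifting $\sigma_{\varpi_q}$ fixes $K'$. Evaluating \eqref{eq:rel} on it and using (b) gives
\[ \sum_id\lambda_i\,\varphi_c(\delta_itg_n)=0\qquad\text{for all }t\in\hK^\times. \]
By Proposition \ref{prop:equi}, applied to a subsequence, $d\lambda_1\varphi_c$ is constant on each component on which $\eta\circ\nr$ takes a certain value. Frobenius exchanges the two values, as $q$ is inert, and $\varphi_c(\Fr\,x)=\Fr_q\,\varphi_c(x)$ because $c$ is defined over $F$. So $d\lambda_1\varphi_c$ is constant on every component.

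Lemmas \ref{lem:glue} and \ref{lem:eis} now show that $d\lambda_1\Theta_w\bar c$ vanishes on the identity component of $\bar X$. This class is $G_F$-invariant, and $G_F$ permutes the components transitively, so it is zero.
\end{proof}

\section{Non-vanishing in anticyclotomic towers}

In this section $B$ is split at $S$, and may be definite or indefinite.

\subsection{Passage to the limit}

\begin{proposition}
\label{prop:main}
Let $\delta_1,\dots,\delta_h$ be $S$-independent, and let $\lambda_i\in\cO^\times$. Let $\phi_n\in\Pi$ be indexed by a sequence $n\to\infty$. Suppose that the vectors $g_n^{-1}\phi_n$ are non-zero and lie in a finite-dimensional subspace. Then $\sum_i\lambda_iz(\delta_i\phi_n)\ne0$ for all but finitely many $n$.
\end{proposition}

\begin{proof}
Suppose not. Rescaling the $\phi_n$ and passing to a subsequence, we may assume that the sum always vanishes, that $\eta(\nr g_n)=\mathsf s$ is constant, and that $g_n^{-1}\phi_n$ converges to some $\phi_\infty\neq0$. Choose $w\nmid\ell$ at which the whole subspace is spherical.

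Suppose $B$ is indefinite. Scale so that the $g_n^{-1}\phi_n$ lie in a lattice on which $j$ lifts to $\varprojlim H^1(X,T/\ell^m)$. For fixed $m$ and large $n$, the vectors $g_n^{-1}\phi_n$ and $\phi_\infty$ have the same image $c_m\in H^1(X,T/\ell^m)$. The relation holds integrally after multiplication by $d$, so $\sum_id\lambda_ic_m([\delta_ig_n])=0$. Proposition \ref{prop:torsor} gives $d^2\Theta_w\bar c_m=0$ for every $m$. Hence $\Theta_wj(\phi_\infty)$ vanishes on $\bar X$. This contradicts \eqref{eq:theta} and Proposition \ref{prop:j}.

Suppose $B$ is definite. Scale so that all the functions are $\cO$-valued, and apply Proposition \ref{prop:equi} to $\lambda_i\phi_\infty\bmod\ell^m$ for each $m$. We find that $\phi_\infty$ is $\hB^1$-invariant on the set $\{\eta\circ\nr=\mathsf s\}$. Applying $\Theta_w$ shows that it vanishes there. So $(\eta\circ\nr)\phi_\infty=-\mathsf s\,\phi_\infty$, and $\pi\cong\pi\otimes\eta$. This is impossible, since $f$ has no CM by $K$.
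\end{proof}

\subsection{Test vectors}
\label{sect:test}

Let $(f,\chi_0)$ be admissible. Characters $\nu$ of $\Gamma_S$ are trivial on $K_v^\times$ for non-split $v\notin S$. So the set $\Sigma$ attached to $\chi_0\nu$ is the same for all $\nu$ whose conductor is large at every $P\in S$, and it is disjoint from $S$. Let $B$ be the corresponding algebra.

Let $\phi^S\in\bigotimes'_{v\notin S}\pi_v$ be \emph{any} non-zero vector on which each $C_v$ acts by the smooth part of $\chi_{0,v}^{-1}$. Such vectors exist: at non-split places by the definition of $\Sigma$, and at split places by the Kirillov model. Let $\phi_P\in\pi_P$ be the new vector, and put
\[ \phi_n=\phi^S\otimes g_n\Big(\bigotimes_{P\in S}\phi_P\Big)\otimes e_{\chi_0}. \]

\begin{theorem}
\label{thm:exist}
Let $S$ be arbitrary and $r\ge1$. If all $n_P$ are sufficiently large, then for every character $\nu_0$ of $\Gamma_S$ of conductor $n$, there is a character $\nu$ of $\Gamma_S$ which agrees with $\nu_0$ on $\prod_PU_{P,n_P-r}$ and satisfies $z_{\chi_0\nu}(\phi_n)\ne0$.
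\end{theorem}

\begin{proof}
Suppose there is a sequence of counterexamples with $n\to\infty$. For $n_P\ge2r$, the function $\psi_P(y)=\nu_0(1+\varpi^{n_P}y\theta)$ is a character of $P^{-r}/\cO_{F,P}$, non-trivial on $P^{-1}$. We may assume that the $\psi_P$ are constant along the sequence, and take values in $L$. Put
\[ \phi_P'=\N P^{-r}\sum_{y\in P^{-r}/\cO_{F,P}}\psi_P(y)\,u(y)\phi_P. \]
In the Kirillov model, this is the restriction of $\phi_P$ to a coset $a+P^r$, with $a$ a unit. The new vector vanishes nowhere on the units, so $\phi'_P\neq0$.

Define $\phi_n'$ like $\phi_n$, using the $\phi_P'$. By \eqref{eq:limit}, for large $n$ it is the projection of $\phi_n$ to the $(\chi_0\nu_0)^{-1}$-eigenspace of $C^S\prod_PU_{P,n_P-r}$. Hence $z(\phi'_n)=\sum_\nu z_{\chi_0\nu}(\phi_n)$, where $\nu$ runs over the characters of $\cG_S$ agreeing with $\nu_0$ on $\prod_PU_{P,n_P-r}$. If the $\delta_i$ represent $\Delta$, then
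\[ \sum_i\chi_0(\delta_i)\,z(\delta_i\phi'_n)=\#\Delta\sum_{\nu|_\Delta=1}z_{\chi_0\nu}(\phi_n)=0. \]
But the vectors $g_n^{-1}\phi'_n$ are non-zero and lie in $\phi^S\otimes(\bigotimes\phi_P')\otimes W^*$. This contradicts Lemma \ref{lem:indep} and Proposition \ref{prop:main}.
\end{proof}

\subsection{Galois conjugation}

\begin{corollary}
\label{cor:all}
Let $S$ be as in Theorem A. If all $n_P$ are sufficiently large, then $z_{\chi_0\nu}(\phi_n)\ne0$ for every character $\nu$ of $\Gamma_S$ of conductor $n$.
\end{corollary}

\begin{proof}
Take $L$ such that $\chi_0$ and the $\phi_n$ are defined over it. The action of $G_L$ on roots of unity has open image in $\prod_{P\in S}\ZZ_p^\times$, because the primes $p$ are distinct. Choose $r$ such that this image contains $\prod(1+p^r\ZZ_p)$.

For large $n_P$, the image of $U_{P,n_P}$ in $\Gamma_{\{P\}}\cong\ZZ_p$ has index $p^r$ in that of $U_{P,n_P-r}$. So the character $\nu$ given by Theorem \ref{thm:exist} has the form $\nu_0^a$, with $a\equiv1$ modulo $\prod p^r$. It is therefore conjugate to $\nu_0$ over $L$, and $z_{\chi_0\nu_0}(\phi_n)\neq0$.
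\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose there are infinitely many exceptions $\nu=\prod_P\nu_P$. After passing to a subsequence, each $\nu_P$ is either constant or has conductor tending to infinity. Absorb the constant factors into $\chi_0$, and remove their primes from $S$. Corollary \ref{cor:all} then gives a contradiction, using Waldspurger's theorem in the definite case.
\end{proof}

\section{Selmer groups}

We now prove Theorem B, in the notation of \S\ref{sect:finite}. Put $A=T(\chi)$, $A'=\Hom(A,\cO(1))$ and $H=H_1$. We may assume that $y=\cor_{H/K}y_1$ is non-torsion. Let $s\in H^1_\f(K,A')$. We fix cocycles representing these classes, and denote them by the same letters.

\subsection{Local conditions}

\begin{lemma}
\label{lem:norm}
Let $v$ be a finite place of $H$. There is an integer $b$ such that, for every finite unramified extension $H'/H_v$, the class $\ell^bs$ is a corestriction from $H^1_\f(H',A')$.
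\end{lemma}

\begin{proof}
For $v\nmid\ell$, the group $H^1(H_v,A')$ is finite. For $v\mid\ell$, put $V'=A'[1/\ell]$, and write $s=\exp(x)$ with $x\in\mathbf D_{\mathrm{dR}}(V')$. For large $i$, the Bloch--Kato exponential \cite{BK} is the connecting map of the exact sequence of Banach representations
\[ 0\to V'\to(\mathbf B_{\mathrm{cris}}^{\varphi=1}\cap t^{-i}\mathbf B^+_{\mathrm{dR}})\otimes V'\to(t^{-i}\mathbf B^+_{\mathrm{dR}}/\mathbf B^+_{\mathrm{dR}})\otimes V'\to0. \]
The elements $ax$, for $a\in W(\overline{\mathbf F}_\ell)$, form a bounded subset of the last term. By the open mapping theorem they have bounded lifts. So the classes $\exp(ax)$ are represented by cocycles with values in one lattice $\ell^{-b}A'$. Given $H'$, choose such an $a\in H'$ of trace 1. Then $\cor\exp(ax)=s$ in $H^1(H_v,V')$, and we enlarge $b$ to kill the torsion of $H^1(H_v,A')$.
\end{proof}

\subsection{The derived class}

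Let $E_m$ be the smallest Galois extension of $F$ which contains $H$ and trivialises $T$, $\chi$ and $\chi_{\mathrm{cyc}}$ modulo $\ell^m$. We let $\tau$ act on $A$ through its action on $T$.

\begin{proposition}
\label{prop:recip}
There is an integer $b$ with the following property. For every $m$, and almost every prime $q$ with $\Fr_q=\tau$ on $E_m$, we have
\[ \ell^b\langle\tau\,y(\Fr_q^2),s(\Fr_q^2)\rangle\equiv0\pmod{\ell^m}. \]
\end{proposition}

\begin{proof}
Such a prime $q$ is inert in $K$ and splits completely in $H/K$. Modulo $\ell^m$ we have $\N q\equiv-1$, $a_q\equiv0$ and $\omega_q\equiv1$, where $\omega_q=\omega(\varpi_q)$. Write $\Fr$ for the action of $\Fr_q$ on $T$. The Frobenius of $K_q$ acts on $A$ as $\Phi=\omega_q^{-1}\Fr^2$, and $\Phi-1$ is injective by purity.

Let $g=\diag(\varpi_q,1)$. The extension $H_g/H$ is cyclic of degree $\N q+1$, totally ramified above $q$ and unramified elsewhere. The conjugates of $[g]$ make up $T_q[1]$, and they all reduce to $\Fr[1]$ at every level prime to $q$; see \cite[\S4]{nekovar07}. The class $c$ extends to the integral model at $q$, because its residue lies in $H^0(X_{U,k},\cW^\circ\otimes T(-1))$, which is zero by weights. Hence
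\begin{equation}
\label{eq:ES}
\cor y_g=a_qy_1,\qquad y_g(\Phi)=\Fr\,y_1(\Phi)\ \text{ in }A/(\Phi-1)A,
\end{equation}
the second relation holding at every place above $q$.

Let $\sigma$ generate $\Gal(H_g/H)$. Let $R=\cO[\sigma]$ be the group ring, with augmentation $\aug$, and let $I$ be the augmentation ideal of $R/\ell^m$. By Shapiro's lemma, $y_g$ is represented by a cocycle $\mathbf y:G_H\to A\otimes R$, which we may choose with $\aug\mathbf y=a_qy_1$. Modulo $\ell^m$ it takes values in $A\otimes I$. Projecting to $I/I^2=(\cO/\ell^m)(\sigma-1)$ gives a class $\kappa\in H^1(H,A/\ell^m)$. We compute its local pairings with $s$.

\emph{Places $v\nmid q$.} Outside a fixed finite set of places, $\kappa$ and $s$ are unramified and pair to zero. At the remaining places, Lemma \ref{lem:norm} gives $\ell^bs=\aug\mathbf s$, with $\mathbf s\in H^1_\f(H_v,A'\otimes R)$ and $b$ independent of $m$ and $q$. The $R$-valued Tate pairing of $\mathbf y$ and $\mathbf s$ is zero, since the subgroups $H^1_\f$ are orthogonal. Reducing modulo $\ell^m$ and projecting from $I$ to $I/I^2$ gives $\langle\kappa,\ell^bs\rangle_v=0$.

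\emph{Places $v\mid q$.} Locally $\mathbf y=\mathbf y'+\partial x$, with $x\in A\otimes R$ and $\mathbf y'$ unramified. By \eqref{eq:ES} we may take $\mathbf y'(\Phi)=\Fr\,y_1(\Phi)\otimes\sum_i\sigma^i$. For a lift of $\sigma$ to inertia we have $\kappa(\sigma)=\aug x$. Applying $\aug$ to $\mathbf y(\Phi)$, and using $a_q=\Fr+\N q\,\omega_q\Fr^{-1}$, gives
\[ (\Phi-1)\aug x=\big(a_q-(\N q+1)\Fr\big)y_1(\Phi)=-\N q\,\omega_q\Fr^{-1}(\Phi-1)\,y_1(\Phi). \]
So $\kappa(\sigma)\equiv\tau\,y_1(\Phi)$. Summing over the places above $q$ gives $(\cor_{H/K}\kappa)(\sigma)\equiv\tau\,y(\Phi)$.

The local pairing of $\cor_{H/K}\kappa$ with $s$ at $q$ is therefore a unit multiple of $\langle\tau y(\Phi),s(\Phi)\rangle$. The proposition follows from global reciprocity.
\end{proof}

\subsection{Proof of Theorem B}

Let $E_\infty=\bigcup E_m$, and write $h^\tau=\tau h\tau^{-1}$. For $h\in G_{E_\infty}$ we have $(\tau h)^2=h^\tau h$. Approximating $\tau h$ by Frobenius elements in Proposition \ref{prop:recip}, and letting $m\to\infty$, we obtain
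\begin{equation}
\label{eq:quad}
\big\langle\tau\big(y(h)+y(h^\tau)\big),\ s(h)+s(h^\tau)\big\rangle=0\qquad(h\in G_{E_\infty}).
\end{equation}

The Lie algebra of $\Gal(E_\infty/K)$ is reductive. It acts semisimply on $V(\chi)$, and has no invariants there, by weights. So $H^1(E_\infty/K,V(\chi))=0$, and classes in $H^1(K,V(\chi))$ are determined by their restrictions to $G_{E_\infty}$.

Via $V(\chi)^\tau\cong V(\chi)^*(1)$, the conjugate $s^\tau$ is a class in $H^1_\f(K,V(\chi))$, and such classes span this group. Suppose that $s^\tau$ is not a multiple of $y$. The representations $V(\chi)$ and $V(\chi)^\tau$ are absolutely irreducible, and by hypothesis they have different determinants. So the image of the equivariant homomorphism
\[ h\mapsto\big(y(h),s(h^\tau),y(h^\tau),s(h)\big) \]
spans $V(\chi)^2\oplus(V(\chi)^\tau)^2$. A quadratic form vanishing on an additive subgroup vanishes on its span. But the quadratic form in \eqref{eq:quad} is non-zero, a contradiction. Hence $y$ spans $H^1_\f(K,V(\chi))$.

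For the last assertion, note that $\chi/\chi^\tau=(\chi_0/\chi_0^\tau)\nu^2$ when $\chi=\chi_0\nu$. This has order dividing 2 for only finitely many $\nu$. \qed

\section{Coleman families}

We now take $F=\QQ$, $\ell=p$ and $S=\{p\}$, and adopt the hypotheses and notation of \cite{JLZ}. Every Heegner pair $(f,\chi)$ of finite type $(p^n,\mathfrak N)$ is admissible of sign $-1$, with $B=M_2(\QQ)$.

\subsection{Generalised Heegner classes}

\begin{proposition}
\label{prop:jlz}
Suppose $f$ has no CM by $K$. Among the Heegner pairs $(f,\chi)$ of a fixed $\infty$-type and of finite type $(p^n,\mathfrak N)$, with $n$ arbitrary, all but finitely many satisfy $z^{[f,\chi]}_{\textup{\'et}}\ne0$.
\end{proposition}

\begin{proof}
These characters lie in finitely many families $\chi=\chi_0\nu$, so we may consider one family. The class $z^{[f,\chi]}_{\textup{\'et}}$ is defined using the new vector of $f$ and a CM point of conductor $p^n$. These points are $p$-power isogenous to each other. Any two optimal embeddings of a quadratic $\ZZ_p$-order in $M_2(\ZZ_p)$ are conjugate under $\GL_2(\ZZ_p)$. So, up to the action of $\hK^\times$, the point is $[g^pg_n]$, with $g^p$ independent of $n$.

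The class is therefore a non-zero multiple of $z_\chi(\phi^p\otimes g_n\phi_p\otimes e_{\chi_0})$, where $\phi^p$ is the $g^p$-translate of the new vector away from $p$. By the definition of the finite type, each $\cO_{K,v}^\times$ with $v\neq p$ acts on $\phi^p$ by $\chi_{0,v}^{-1}$.

At a prime $v\ne p$ ramified in $K$, we replace $\phi_v$ by its projection to the $\chi_{0,v}^{-1}$-eigenspace of $K_v^\times$. This does not change $z_\chi$. The projection is non-zero, since a uniformiser of $K_v$ moves $\phi_v$ to the spherical vector of an adjacent vertex, and the two are linearly independent. We now have a test vector as in \S\ref{sect:test}, and Corollary \ref{cor:all} applies.
\end{proof}

\subsection{Proof of Theorem C}

Let $(f,\alpha)$ be a classical specialisation of $\cF$ without CM by $K$, and fix an irreducible component of the smooth space $\tilde V$. It contains a component of the fibre over $(f,\alpha)$. This fibre is a torsor under the character space of the ring class tower of $p$-power conductor. So the component contains infinitely many points $x=(f,\alpha,\chi)$, with $(f,\chi)$ a Heegner pair of a fixed $\infty$-type.

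By Proposition \ref{prop:jlz} and Theorem B, we may choose $x$ so that $z^{[f,\chi]}_{\textup{\'et}}$ is non-zero and spans $H^1_\f(K,V(\chi))$. By \cite[Theorem A]{JLZ}, the specialisation of $z_\cF$ at $x$ is a non-zero multiple of this class.

Since $H^0(K,V(\chi))=0$, the Galois cohomology of the family is computed near $x$ by a complex of free modules in degrees 1 and 2. Its $H^1$ is therefore torsion-free at $x$, and so $z_\cF$ is non-torsion on this component.

By \cite[\S6.4]{JLZ}, $z_\cF$ is a section of $H^1$ of the Selmer complex. That complex is perfect, and its derived specialisation at $x$ has $H^1$ equal to $H^1_\f(K,V(\chi))$. By semicontinuity the generic rank of the Selmer sheaf is at most one, and hence it is exactly one. \qed

\begin{thebibliography}{DLLZ23}

\bibitem[AN10]{AN} E.~Aflalo and J.~Nekov\'a\v{r}, \emph{Non-triviality of CM points in ring class field towers}, Israel J. Math. \textbf{175} (2010).

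\bibitem[BD90]{BD} M.~Bertolini and H.~Darmon, \emph{Kolyvagin's descent and Mordell--Weil groups over ring class fields}, J. Reine Angew. Math. \textbf{412} (1990).

\bibitem[BDP13]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013).

\bibitem[BK90]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[Bur17]{burungale2} A.~Burungale, \emph{On the non-triviality of the $p$-adic Abel--Jacobi image of generalised Heegner cycles modulo $p$, II: Shimura curves}, J. Inst. Math. Jussieu \textbf{16} (2017).

\bibitem[Bur20]{burungale1} A.~Burungale, \emph{On the non-triviality of the $p$-adic Abel--Jacobi image of generalised Heegner cycles modulo $p$, I: modular curves}, J. Algebraic Geom. \textbf{29} (2020).

\bibitem[Car86a]{carayol1} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986).

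\bibitem[Car86b]{carayol2} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem[CaH18]{castellahsieh} F.~Castella and M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. \textbf{370} (2018).

\bibitem[ChH18]{chidahsieh} M.~Chida and M.-L.~Hsieh, \emph{Special values of anticyclotomic $L$-functions for modular forms}, J. Reine Angew. Math. \textbf{741} (2018).

\bibitem[Cor02]{cornut} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[CV05]{CV05} C.~Cornut and V.~Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. \textbf{10} (2005).

\bibitem[CV07]{CV07} C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, $L$-functions and Galois representations, LMS Lecture Note Ser. 320, 2007.

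\bibitem[DM93]{DM} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem[DR73]{DR} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349, 1973.

\bibitem[DLLZ23]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Dis22]{disegni} D.~Disegni, \emph{The universal $p$-adic Gross--Zagier formula}, Invent. Math. \textbf{230} (2022).

\bibitem[Fou13]{fouquet} O.~Fouquet, \emph{Dihedral Iwasawa theory of nearly ordinary quaternionic automorphic forms}, Compos. Math. \textbf{149} (2013).

\bibitem[How06]{howard} B.~Howard, \emph{Special cohomology classes for modular Galois representations}, J. Number Theory \textbf{117} (2006).

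\bibitem[Hun17]{hung} P.-C.~Hung, \emph{On the non-vanishing mod $\ell$ of central $L$-values with anticyclotomic twists for Hilbert modular forms}, J. Number Theory \textbf{173} (2017).

\bibitem[Iha75]{ihara} Y.~Ihara, \emph{On modular curves over finite fields}, Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.

\bibitem[Jar99]{jarvis} F.~Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. \textbf{116} (1999).

\bibitem[JLZ21]{JLZ} D.~Jetchev, D.~Loeffler and S.~L.~Zerbes, \emph{Heegner points in Coleman families}, Proc. Lond. Math. Soc. \textbf{122} (2021).

\bibitem[KO20]{KO} S.~Kobayashi and K.~Ota, \emph{Anticyclotomic main conjecture for modular forms and integral Perrin-Riou twists}, Adv. Stud. Pure Math. \textbf{86} (2020).

\bibitem[Kol90]{kolyvagin} V.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

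\bibitem[LZ17]{liuzhu} R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

\bibitem[LPV26]{LPV} M.~Longo, M.~R.~Pati and S.~Vigni, \emph{Anticyclotomic Iwasawa main conjectures for modular forms}, arXiv:2603.22483.

\bibitem[MT94]{MT} G.~A.~Margulis and G.~M.~Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. \textbf{116} (1994).

\bibitem[Maz84]{mazur} B.~Mazur, \emph{Modular curves and arithmetic}, Proceedings of the ICM (Warsaw, 1983), PWN, 1984.

\bibitem[Nek92]{nekovar92} J.~Nekov\'a\v{r}, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. \textbf{107} (1992).

\bibitem[Nek07]{nekovar07} J.~Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, $L$-functions and Galois representations, LMS Lecture Note Ser. 320, 2007.

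\bibitem[PR16]{PR} G.~Prasad and A.~Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. \textbf{292} (2016).

\bibitem[Rat95]{ratner} M.~Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. \textbf{77} (1995).

\bibitem[Roh84]{rohrlich} D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984).

\bibitem[Sai09]{saito} T.~Saito, \emph{Hilbert modular forms and $p$-adic Hodge theory}, Compos. Math. \textbf{145} (2009).

\bibitem[Vat02]{vatsal02} V.~Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[Vat03]{vatsal03} V.~Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. \textbf{116} (2003).

\bibitem[Wal85]{waldspurger} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985).

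\bibitem[YZZ13]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, 2013.

\end{thebibliography}

\end{document}
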